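\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\D}{\Delta}
\newcommand{\p}{\partial}
\newcommand{\cL}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Conv}{\operatorname{Conv}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\title[Extremal metrics on toric weak del Pezzo surfaces]{Extremal metrics in every K\"ahler class\\ on toric weak del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

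\begin{abstract}
We prove that every K\"ahler class on a smooth compact toric surface with nef anticanonical bundle is uniformly relatively $K$-stable, and hence contains an extremal metric. In particular, this solves Calabi's existence problem for all K\"ahler classes on the toric del Pezzo surfaces. The conclusion can fail as soon as the surface contains one $(-3)$-curve. The proof combines a second variation of the modified Futaki invariant with weighted isoperimetric inequalities for polygons. It never computes the extremal vector field and uses no machine calculation.
\end{abstract}

\maketitle

\section{Introduction}

Calabi asked which K\"ahler classes on a compact complex manifold contain an extremal metric. The Yau--Tian--Donaldson program relates this question to $K$-stability. For constant scalar curvature (cscK) metrics, a uniform version of the correspondence holds \cite{Tru}, although the original version fails \cite{Liu}. Even when such a correspondence is available, one still has to decide which classes are stable. In this paper we decide this for all classes on toric surfaces with nef anticanonical bundle.

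A K\"ahler class on a smooth compact toric surface $X$ corresponds to a polygon
\[
\D=\{x\in\R^2 : L_j(x)=\langle u_j,x\rangle+\lambda_j\geq0 \text{ for all } j\},
\]
where the \emph{normals} $u_j\in\Z^2$ are the primitive generators of the fan and $\lambda_j\in\R$. Let $d\sigma$ be the measure on $\p\D$ given on the $j$-th edge by $|dL_j\wedge d\sigma|=dx$. By \cite{D02,ZZ08}, the modified Futaki invariant is the functional
\begin{equation}\label{eq:L}
\cL_\D(f)=\int_{\p\D}f\,d\sigma-\int_\D Af\,dx .
\end{equation}
Here $A=\bar S+\theta_\D$ is the unique affine function for which $\cL_\D$ vanishes on affine functions. These definitions make sense for any polygon with primitive integral normals.

\begin{definition}
A convex function on $\D$ is \emph{normalized} if it is nonnegative and vanishes at the barycenter. We call $\D$ \emph{uniformly relatively $K$-stable} if there is $\delta>0$ such that $\cL_\D(f)\geq\delta\int_{\p\D}f\,d\sigma$ for all normalized continuous convex $f$.
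\end{definition}

Our starting point is the following form of a question of Mabuchi, stated by Yotsutani and Zhou \cite[Problem 1.3]{YZ}.

\begin{problem}\label{prob}
Is every polarization of a toric Fano manifold relatively $K$-stable?
\end{problem}

For the anticanonical polarization the answer is positive in dimension two \cite{ZZ08}. Threefolds are studied in \cite{YZ,NS}, and a counterexample of dimension ten is announced in \cite{HSY}.

For arbitrary polarizations the problem has, to our knowledge, remained open even for surfaces. Calabi \cite{Ca} constructed extremal metrics in all classes on the Hirzebruch surfaces. On the blow-ups of $\C P^2$ at two or three general points, existence was known only in parts of the K\"ahler cone. Arezzo, Pacard and Singer \cite{APS} treated small exceptional curves. Chen, LeBrun and Weber \cite{CLW} and LeBrun \cite{LeB} treated ranges of classes in which bubbling can be excluded. Wang and Zhou \cite{WZ} studied the classes with vanishing Futaki invariant, where Donaldson's theorem \cite{D09} applies. They also found an unstable Delzant polygon with nine edges. See \cite{DM} for a recent numerical search among octagons.

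Our main result covers the whole K\"ahler cone, for a larger class of surfaces.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth compact toric surface such that $-K_X$ is nef. Then every K\"ahler class on $X$ contains an extremal K\"ahler metric. In particular, this holds on every toric del Pezzo surface.
\end{theorem}

There are sixteen such surfaces. Four of them are $\C P^2$ or Hirzebruch surfaces, and the other twelve have $3\leq b_2\leq7$. We deduce the theorem from a statement about polygons which does not require Delzant's condition.

\begin{theorem}\label{thm:polygon}
If the normals of a polygon $\D$ lie on the boundary of a reflexive polygon, then $\D$ is uniformly relatively $K$-stable.
\end{theorem}

An extremal metric is cscK exactly when the Futaki invariant vanishes. In an integral class, its existence implies relative $K$-polystability \cite{SS} and asymptotic Chow stability relative to a maximal torus \cite{Mab,Sey}. So we obtain:

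\begin{corollary}
Let $X$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item A K\"ahler class on $X$ contains a cscK metric if and only if its Futaki invariant vanishes.
\item Every polarization of $X$ is relatively $K$-polystable, and asymptotically Chow stable relative to a maximal torus. Thus Problem \ref{prob} has a positive answer in dimension two.
\end{enumerate}
\end{corollary}

The bundle $-K_X$ is nef if and only if all invariant curves have self-intersection at least $-2$. This bound is sharp.

\begin{proposition}\label{prop:sharp}
There is a smooth toric surface with one invariant $(-3)$-curve, and with all other invariant curves of self-intersection at least $-2$, which has a polarization containing no extremal metric.
\end{proposition}

Here is the idea of the proof. Deform $\D$ to a square. If stability is lost on the way, then at the critical moment $\cL_\D$ has a zero minimum at a function $\ell_+=\max(\ell,0)$ with $\ell$ affine. The chord $\{\ell=0\}$ cuts $\D$ into two pieces. At a weighted barycenter of each piece, $A$ equals a weighted ratio of perimeter to area, and we bound these ratios from below. On the chord, the second variation bounds $A$ from above. No affine function satisfies all three bounds.

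The paper is arranged as follows. Section \ref{sec:prelim} contains the facts we need about reflexive polygons and the reduction to the functions $\ell_+$. Section \ref{sec:null} treats the second variation, and Section \ref{sec:pieces} the isoperimetric inequalities. The two theorems are proved in Section \ref{sec:proof}, and Proposition \ref{prop:sharp} in Section \ref{sec:example}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Toric surfaces with nef anticanonical bundle}

If $-K_X$ is nef, the normals are the boundary lattice points of a reflexive polygon. Up to $GL(2,\Z)$ there are sixteen reflexive polygons \cite[\S8.3]{CLS}, and each is contained in one of
\begin{gather*}
\Pi_1=[-1,1]^2,\qquad \Pi_2=\Conv\{(2,-1),(-1,2),(-1,-1)\},\\
\Pi_3=\Conv\{(2,-1),(0,1),(-2,-1)\}.
\end{gather*}
We fix one of these three polygons and call it $\Pi$. A \emph{$\Pi$-polygon} is a polygon whose normals are among the boundary lattice points of $\Pi$. Put
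\[
Q=\{v\in\R^2:\langle u,v\rangle\geq-1\text{ for all }u\in\Pi\}.
\]
In all three cases $-\Pi\subset3\Pi$, and so $-Q\subset3Q$. If $u$ is a boundary lattice point, then $-u\notin\Int\Pi$, so $\langle u,v\rangle=1$ for some $v\in Q$. For a $\Pi$-polygon $\D$, an affine function $\ell$ and $v\in Q$, the divergence theorem gives
\begin{equation}\label{eq:flux}
\int_{\p\D}\ell_+\,d\sigma\geq-\int_{\p\D}\ell_+\langle u,v\rangle\,d\sigma=d\ell(v)\Vol(\D\cap\{\ell>0\}),
\end{equation}
where $u$ denotes the normal along $\p\D$.

\begin{lemma}\label{lem:pairs}
Two distinct boundary lattice points $u_0,u_1$ of $\Pi$ satisfy one of the following.
\begin{enumerate}
\item[(a)] $u_1=-u_0$. Take a lattice basis in which $u_0=(0,1)$. For each of the half-planes $\pm\alpha>0$ there is $c>0$ such that the boundary lattice points $(\alpha,\beta)$ in it have $1/|\alpha|\geq c$, and their slopes $\beta/\alpha$ lie in an interval of length $4c$.
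\item[(b)] $u_0$ and $u_1$ lie on a common edge of $\Pi$.
\item[(c)] Up to order and a symmetry of $\Pi$, the pair occurs in Table \ref{table}.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), inspection shows two possibilities for each half-plane. Either $|\alpha|=1$ throughout and the slopes vary by at most $4$, or there are three points with $|\alpha|=1,2,1$ and the slopes vary by $1$. Take $c=1$ or $c=\frac12$ accordingly.

The polygons $\Pi_1,\Pi_2,\Pi_3$ have $28,36,28$ unordered pairs. Of these, $4,3,2$ are of type (a) and $12,18,16$ are of type (b). The orbits in the table account for the other $12,15,10$.
\end{proof}

\begin{table}[ht]
\caption{Pairs of type (c)}\label{table}
\footnotesize
\begin{tabular}{ccccclcc}
\toprule
Row&$\Pi$&$u_1$&$u_0$&Orbit size&Vertices $(\alpha,\beta)$ of $\Pi$&$(\mu,\mu')$&$(\mu,\mu')^*$\\
\midrule
1&$\Pi_1$&$(1,0)$&$(0,1)$&4&$\pm(1,1),\ \pm(1,-1)$&$(0,0)$&$(0,0)$\\
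2&$\Pi_2$&$(0,1)$&$(-1,1)$&3&$(1,1),(-2,1),(1,-2)$&$(0,1)$&$(0,1)$\\
3&$\Pi_3$&$(1,-1)$&$(1,0)$&2&$(1,1),(-1,1),(1,-3)$&$(0,2)$&$(0,0)$\\
4&$\Pi_1$&$(1,-1)$&$(0,1)$&8&$\pm(1,2),\ \pm(1,0)$&$(1,-1)$&$(0,0)$\\
5&$\Pi_2$&$(1,0)$&$(-1,1)$&6&$(1,2),(-2,-1),(1,-1)$&$(1,0)$&$(0,-1)$\\
6&$\Pi_3$&$(0,-1)$&$(1,0)$&2&$(1,2),(-1,0),(1,-2)$&$(1,1)$&$(0,0)$\\
7&$\Pi_3$&$(0,1)$&$(1,-1)$&2&$(1,2),(-3,-2),(1,0)$&$(1,-\frac13)$&$(2,-1)$\\
8&$\Pi_2$&$(2,-1)$&$(-1,1)$&6&$(1,3),(-2,-3),(1,0)$&$(2,-1)$&$(1,-\frac13)$\\
9&$\Pi_3$&$(-1,-1)$&$(1,0)$&2&$(1,3),(-1,-1),(1,-1)$&$(2,0)$&$(0,0)$\\
10&$\Pi_3$&$(-2,-1)$&$(1,0)$&2&$(1,4),(-1,-2),(1,0)$&$(3,-1)$&$(0,0)$\\
\bottomrule
\end{tabular}
\end{table}

The table is read as follows. The entry $(\alpha,\beta)$ stands for $\alpha u_1+\beta u_0$. The first vertex is $(1,K)$ with $1\leq K\leq4$. The pair $u_1,u_0$ is a lattice basis, and the boundary lattice points in the cone that it spans are
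\begin{equation}\label{eq:chain}
u_1,\quad u_1+u_0,\quad\dots,\quad u_1+Ku_0,\quad u_0 .
\end{equation}
We write vectors $v$ in the dual coordinates $(\langle u_1,v\rangle,\langle u_0,v\rangle)$. The numbers $\mu,\mu'$ satisfy
\begin{equation}\label{eq:mu}
(\mu,-1)\in Q,\qquad(\mu',1)\in Q,
\end{equation}
as one checks on the listed vertices. Row $j^*$ means row $j$ with $u_0$ and $u_1$ exchanged, and the last column gives $\mu,\mu'$ for that row.

\subsection{Reduction of relative $K$-stability}

The analytic input is the following theorem. It results from the properness estimates of \cite{D02,ZZ08} and the existence theorems of Chen--Cheng \cite{CC} and He \cite{He}. See \cite{Apo} for an exposition, and also \cite{NS}.

\begin{theorem}\label{thm:YTD}
A K\"ahler class on a compact toric manifold contains an extremal metric if its moment polytope is uniformly relatively $K$-stable.
\end{theorem}

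We call $\ell_+$ a \emph{crease function} if the affine function $\ell$ takes both signs on $\D$.

\begin{proposition}\label{prop:crease}
If $\cL_\D$ is positive on all crease functions, then the polygon $\D$ is uniformly relatively $K$-stable.
\end{proposition}

The reduction to crease functions is due to Donaldson \cite{D02} for positive $A$, and to Wang and Zhou \cite{WZ} in general. We need the uniform conclusion with no assumption on the sign of $A$, so we include a proof.

\begin{lemma}\label{lem:cells}
Let $\cL$ have the form \eqref{eq:L}, where $A$ is affine and $d\sigma$ has positive constant density on each edge. Suppose that $\cL\geq0$ on all lower semicontinuous convex functions which are finite in $\Int\D$ and integrable on $\p\D$. If $\cL(f)=0$ for such a function $f$ which is not affine, then $\cL$ vanishes on a crease function.
\end{lemma}

\begin{proof}
A \emph{cell} is a set $\{f=l\}$ meeting $\Int\D$, where $l\leq f$ is affine. Cells are compact and convex. An interior point $x$ at which $f$ is differentiable lies in a unique cell $T_x$. Call a segment \emph{flat} if it lies in a cell. A limit of flat segments whose initial points converge in $\Int\D$ is flat. Moreover:
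\begin{itemize}
\item[(F)] A cell which meets the relative interior of a flat segment contains that segment.
\end{itemize}
Write $A=A_+-A_-$, and put $m_0=A_+dx$ and $m_1=d\sigma+A_-dx$. Then $\int\phi\,dm_0\leq\int\phi\,dm_1$ for all continuous convex $\phi$. By Strassen's theorem \cite{Str}, there are probability measures $P_x$ with barycenter $x$ such that $m_1=\int P_x\,dm_0(x)$. Since $\cL(f)=0$, the measure $P_x$ is supported in $T_x$ for $m_0$-almost every $x$.

\smallskip
\emph{Step 1. No cell has an extreme point in $\Int\D\cap\{A>0\}$.}
Suppose that $x$ is such a point of $T=\{f=l\}$, and let $U$ be a small disc about $x$. There is an affine $g$ with $g(x)>0$ and $g<0$ on $T\setminus U$. For small $\epsilon>0$, the function $\max(f,l+\epsilon g)$ exceeds $f$ near $x$ and equals $f$ outside $U$. So $\cL$ is negative on it, a contradiction.

If $A$ is constant, it is positive, and we go to Step 4. Otherwise we use $y=A$ as the vertical coordinate and call it the height.

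\smallskip
\emph{Step 2. Each interior point of height $-b<0$ is joined by a flat segment to a point of $\p\D$ of height at least $b$.}
Fix $a>0$. Let $U$ be the set of interior points of differentiability $x$ with $\min_{T_x}y\leq-a$ and $\max_{T_x}y\leq a$. The measure $\int_UP_x\,dm_0(x)$ is supported in $\{y\leq a\}$ and agrees with $m_1$ on $U$. Integrating the affine function $a-y$ against it gives
\begin{equation}\label{eq:U}
\int_U y(a-y)\,dx\geq0 .
\end{equation}
Choose a point of height $-a$ in each of these cells, and join every $x\in U$ to the point chosen in $T_x$. By (F), the open segments lie in $U$ and do not cross. So, for $0<s<a$, sliding along them from height $s$ to height $-s$ multiplies distances by at least $(a-s)/(a+s)$. If $w(s)$ is the length of $U\cap\{y=s\}$, it follows that $(a+s)w(-s)\geq(a-s)w(s)$. Hence the region $|y|<a$ makes a nonpositive contribution to \eqref{eq:U}, and $U\cap\{y<-a\}$ has measure zero.

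Letting $a$ run through the positive rationals, we get $\max_{T_x}y\geq-y(x)$ for almost every $x$ of negative height. By Step 1 this maximum is attained on $\p\D$. Taking limits proves the claim.

\smallskip
\emph{Step 3. No cell has an extreme point in $\Int\D\cap\{y\leq0\}$.}
Suppose that $x_0$ is such a point, of height $y_0$. By (F), it is not in the relative interior of any flat segment. Fix two interior points of height $y_0$, one on each side of $x_0$. Lower them to a height $-b<y_0$, and let $S,S'$ be the segments given by Step 2. If $-b$ is close to $y_0$, then $S$ passes to the left of $x_0$ and $S'$ to the right. Otherwise a limit would be a horizontal flat segment with $x_0$ in its relative interior. No cell contains both $S$ and $S'$, so they are disjoint at heights in $(-b,b)$.

Fix $a\in(-y_0,b)$, and let $I$ be the closed horizontal segment from $S$ to $S'$ at height $-a$. Every point of $I$ lies in a cell which reaches height $b$. Indeed, its segment from Step 2 either reaches that height, or meets $S\cup S'$ earlier, in which case (F) applies. So each point of $I$ starts a flat segment which ends at height $b$ and passes to the left or to the right of $x_0$. Both alternatives define nonempty closed subsets of $I$. Thus some $x_1\in I$ has a segment of each kind. They lie in distinct cells $T$ and $T'$, which are separated by a line.

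Let $M$ be the open region between $T$ and $T'$ at heights in $(-a,b)$, and let $g(y)\geq0$ be its width. The function $g$ is convex and $g(-a)=0$. It is not identically zero on $(-a,b)$, since otherwise $T\cap T'$ would be a flat segment passing through $x_0$. Thus $g(y)/(y+a)$ is nondecreasing and nonzero. The weight $(b-y)(y+a)$ on $[-a,b]$ has mean $(b-a)/2>0$, so Chebyshev's integral inequality gives
\begin{equation}\label{eq:M}
\int_M y(b-y)\,dx>0 .
\end{equation}
On the other hand, if $x\in M$, then (F) shows that $T_x\cap\{y<b\}\subset\overline M$. The set $\overline M\cap\{y<b\}$ lies between the two segments from $x_1$, and so misses $\p\D$. Jensen's inequality for $(b-y)_+$ now gives $\int_M(b-y)A_+dx\leq\int_M(b-y)A_-dx$. This contradicts \eqref{eq:M}.

\smallskip
\emph{Step 4.} All extreme points of cells lie on $\p\D$. Since $f$ is not affine, any cell has a one-dimensional face, possibly the cell itself, which is a chord $\D\cap\{\ell=0\}$ through $\Int\D$. By (F), no cell has points on both sides of this chord. So $\ell_+$ is affine on every cell, and
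\[
\cL(\ell_+)=\int\Big(\int\ell_+\,dP_x-\ell_+(x)\Big)dm_0(x)=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:crease}]
Put the origin at the barycenter. Let $d\sigma_0=L_j(0)\,d\sigma$ on the $j$-th edge, and let $\cL_0(f)=\int_{\p\D}f\,d\sigma_0-2\int_\D f\,dx$. This functional vanishes on affine functions. If we write $x=rb$ with $b\in\p\D$, then $dx=r\,dr\,d\sigma_0(b)$. A normalized $f$ satisfies $f(rb)\leq rf(b)$, so $\cL_0(f)\geq\frac13\int_{\p\D}f\,d\sigma_0$. Hence the infimum $s$ of $\cL_\D/\cL_0$ over nonzero normalized continuous convex functions is finite. It suffices to show that $s>0$.

Suppose that $s\leq0$. Then $\cL=\cL_\D-s\cL_0$ is positive on crease functions and nonnegative on continuous convex functions. By monotone approximation with $f(rx)$, $r\uparrow1$, it is nonnegative on the larger class in Lemma \ref{lem:cells}.

Take normalized $f_k$ with $\cL_0(f_k)=1$ and $\cL(f_k)\to0$. The bound $f_k(rb)\leq f_k(b)$ shows that a subsequence converges, locally uniformly in $\Int\D$ and in $L^1(\D)$, to a normalized function $f$. Extend $f$ to $\p\D$ by radial limits. Fatou's lemma gives $\cL(f)\leq0$, so $\cL(f)=0$. If $f$ were zero, then $\int_{\p\D}f_k\,d\sigma\to0$, contrary to $\cL_0(f_k)=1$. Now Lemma \ref{lem:cells} gives a contradiction.
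\end{proof}

\section{Crease functions with vanishing Futaki invariant}\label{sec:null}

The main step in the proof is the following.

\begin{proposition}\label{prop:key}
Let $\D$ be a $\Pi$-polygon. If $\cL_\D$ is nonnegative on all crease functions, then it is positive on all of them.
\end{proposition}

Until the proof is completed in Section \ref{sec:proof}, we suppose that $\cL_\D$ is nonnegative on crease functions and vanishes on one of them, $\ell_+$.

Let $D=\D\cap\{\ell=0\}$ have endpoints $p_0,p_1$. Choose one side of $D$, and let $L_0,L_1$ define the edges which leave $p_0,p_1$ on that side. Their normals are $u_0,u_1$. Put
\[
r_0=\frac1{L_0(p_1)},\qquad r_1=\frac1{L_1(p_0)},\qquad y=r_0L_0,\qquad\zeta=2y-1 .
\]
Then $y\in[0,1]$ is a coordinate on $D$, and $r_1L_1=1-y$ there. Let $A_D(y)$ be the affine function of $y$ which agrees with $A$ on $D$.

\subsection{The second variation}

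\begin{definition}
An affine function $B(y)$ is \emph{$(r_0,r_1)$-admissible} if
\[
\int_0^1B\phi^2\,dy\leq r_0\phi(0)^2+r_1\phi(1)^2
\]
for all affine $\phi$ which are nonnegative on $[0,1]$.
\end{definition}

For $|\tau|\leq1$, let $y_\tau$ be the point where $\zeta=2\tau/(3+\tau^2)$. These points fill $[\frac14,\frac34]$. Taking $\phi=1+\tau\zeta$, we see that admissibility means
\begin{equation}\label{eq:adm}
\Big(1+\frac{\tau^2}3\Big)B(y_\tau)\leq r_0(1-\tau)^2+r_1(1+\tau)^2\qquad(|\tau|\leq1).
\end{equation}

\begin{lemma}\label{lem:second}
The function $A_D$ is $(r_0,r_1)$-admissible. Consequently $A_D(\frac14)\leq3r_0$, $A_D(\frac12)\leq r_0+r_1$, and
\begin{equation}\label{eq:upper}
A_D(y)\leq\max\{4r_0(1-y),\,4r_1y\}\qquad\text{for }\tfrac14\leq y\leq\tfrac34 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi$ be an affine function on the plane which is positive on $D$. Let $S_\epsilon$ be the part of $\D$ between $D$ and $\{\ell+\epsilon\phi=0\}$. For small $\epsilon$,
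\[
(\ell+\epsilon\phi)_+=\ell_++\epsilon\phi\,1_{\{\ell>0\}}+|\ell+\epsilon\phi|\,1_{S_\epsilon}
\]
off $D$. The last term contributes $O(\epsilon^2)$ to $\cL_\D$, so by minimality the middle term contributes zero. Write $dx=J|d\ell\wedge dy|$. Then $d\sigma=Jr_i|d\ell|$ on $\{L_i=0\}$. Choose the sign of $\epsilon$ so that $S_\epsilon$ is on the chosen side of $D$. We get
\[
0\leq\cL_\D((\ell+\epsilon\phi)_+)=\frac{J\epsilon^2}2\Big(r_0\phi(p_0)^2+r_1\phi(p_1)^2-\int_DA\phi^2\,dy\Big)+O(\epsilon^3).
\]
This proves admissibility. The next two bounds are \eqref{eq:adm} for $\tau=-1$ and $\tau=0$.

Let $H$ be the right side of \eqref{eq:upper} at $y=y_\tau$. Then $2r_0\leq H/(1-\zeta)$ and $2r_1\leq H/(1+\zeta)$. So \eqref{eq:adm} gives
\[
A_D(y_\tau)\leq H\,\frac{1+\tau^2-2\tau\zeta}{(1+\tau^2/3)(1-\zeta^2)}=H\,\frac{9+3\tau^4}{9+2\tau^2+\tau^4}\leq H.\qedhere
\]
\end{proof}

\subsection{The two pieces}

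Let $C_\pm=\D\cap\{\pm\ell\geq0\}$, and define
\[
\rho_\pm=\frac{\int_{C_\pm\cap\p\D}|\ell|\,d\sigma}{\int_{C_\pm}|\ell|\,dx},\qquad
c_\pm=\frac{\int_{C_\pm}x\,|\ell|\,dx}{\int_{C_\pm}|\ell|\,dx}.
\]
Let $z$ be the point where the segment $[c_-,c_+]$ meets $D$.

We use the classical \emph{barycenter bound}: a nonnegative affine function on a convex body in $\R^n$ is, at the barycenter, at least $1/(n+1)$ times its maximum. Applied to the solid under the graph of $|\ell|$ over $C_\pm$, it gives
\begin{equation}\label{eq:bary}
r_0L_0(c_\pm)\geq\tfrac14,\qquad r_1L_1(c_\pm)\geq\tfrac14,\qquad\text{and hence}\qquad\tfrac14\leq y(z)\leq\tfrac34 .
\end{equation}
In the same way, if $W\geq0$ is concave on $[0,1]$, then the mean of $y$ for the weight $W^2$ lies in $[\frac14,\frac34]$.

Since $\cL_\D$ vanishes on $\ell_+$ and on $(-\ell)_+=\ell_+-\ell$, we have $A(c_\pm)=\rho_\pm>0$. This has the following immediate consequence.

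\begin{lemma}\label{lem:compare}
We have $A(z)>0$, and there is no affine function $B$ on the plane such that
\[
B(z)\geq A(z),\qquad B(c_-)<\rho_-,\qquad B(c_+)\leq\rho_+ .
\]
\end{lemma}

We shall reach a contradiction by constructing such a $B$.

\section{Weighted isoperimetric inequalities}\label{sec:pieces}

In this section we dilate $\D$ so that $r_0=1$. Thus $y=L_0$.

\subsection{Pieces in a strip}

\begin{lemma}\label{lem:strip}
Let $W\geq0$ be a nonzero concave piecewise linear function on $[0,1]$ with $W'(0)-W'(1)\leq4c$, where $c>0$. If $B$ is $(1,1)$-admissible, then
\[
\int_0^1BW^2\,dy<W(0)^2+W(1)^2+2c\int_0^1W\,dy .
\]
\end{lemma}

\begin{proof}
By scaling we may take $c=1$. Write $\langle\cdot\rangle$ for the integral over $0\leq y\leq1$. The mean of $y$ for the weight $W^2$ is $y_\tau$ for some $|\tau|\leq1$. Put
\[
B_\tau=\frac{6(1-\tau^2)+12\tau\zeta}{3-\tau^2}.
\]
For $\phi=a(1+\tau\zeta)+b\zeta$, regarded as a function of $y$, one computes
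\begin{equation}\label{eq:form}
\phi(0)^2+\phi(1)^2-\langle B_\tau\phi^2\rangle=\frac{4b^2}{3-\tau^2}.
\end{equation}
In particular, $B_\tau$ gives equality in \eqref{eq:adm} at $y_\tau$. Hence $\langle BW^2\rangle\leq\langle B_\tau W^2\rangle$, and we may assume $B=B_\tau$. Note that $B\leq2+\frac92\zeta^2$, as one sees from the discriminant.

Write $W=\phi+G$, where $\phi$ is as above and $G$ vanishes at both ends. Then $a\geq0$. The right side of the desired inequality minus the left side is
\[
\frac{4b^2}{3-\tau^2}-2b\langle\zeta BG\rangle+2a\big(1-\langle(1+\tau\zeta)BG\rangle\big)+\langle2G-BG^2\rangle .
\]
Minimizing over $b$, we see that this is at least $2a\big(1-\langle(1+\tau\zeta)BG\rangle\big)+\Psi(G)$, where
\[
\Psi(G)=\big\langle2G-(2+\tfrac92\zeta^2)G^2\big\rangle-\frac{3-\tau^2}4\langle\zeta BG\rangle^2 .
\]
The functional $\Psi$ is concave and $\Psi(0)=0$.

For $|s|<1$, let $G_s$ be the tent function which vanishes at both ends and has its peak $v=1-s^2$ at $\zeta=s$. Its derivative in $y$ drops by $4$ there. So $G$ is a convex combination of $0$ and functions $G_s$. Integration gives
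\begin{gather*}
\langle G_s\rangle=\frac v2,\qquad\langle\zeta G_s\rangle=\frac{vs}6,\qquad\langle\zeta^2G_s\rangle=\frac{v(1+s^2)}{12},\\
\langle G_s^2\rangle=\frac{v^2}3,\qquad\langle\zeta^2G_s^2\rangle=\frac{v^2(1+3s^2)}{30}.
\end{gather*}
It follows that
\[
\langle(1+\tau\zeta)BG_s\rangle=v+s\tau v-\frac{\tau^2v^2}{3-\tau^2}\leq v+\frac34s^2\leq1 .
\]
By the Cauchy--Schwarz inequality,
\[
\frac{3-\tau^2}4\langle\zeta BG_s\rangle^2=\frac{v^2\big((1-\tau^2)s+\tau(1+s^2)\big)^2}{4(3-\tau^2)}\leq\frac{v^2(1+3s^2+s^4)}8 .
\]
Therefore
\[
\Psi(G_s)\geq v-v^2\Big(\frac{49+27s^2}{60}+\frac{1+3s^2+s^4}8\Big)>v-v^2(1+s^2+s^4)=vs^6\geq0 .
\]
By concavity this proves the lemma when $G\neq0$. When $G=0$ we have $a>0$, and the inequality is again strict.
\end{proof}

\subsection{The inner piece}

In the rest of this section $u_1\neq-u_0$. Put $t=r_1$. We replace $\ell$ by a nonzero multiple so that
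\[
\ell=tL_1+y-1 .
\]
The \emph{inner piece} $C_-$ lies in the triangle $\{L_0\geq0,\ L_1\geq0,\ \ell\leq0\}$. The normals along $C_-\cap\p\D$ lie in the cone spanned by $u_0$ and $u_1$. For $k\geq0$ put
\[
B^{k}=4(1-y)-k\ell .
\]
By \eqref{eq:bary}, $y(c_-)\geq\frac14$ and $\ell(c_-)\geq-\frac12$. Hence
\begin{equation}\label{eq:Bk}
B^k(c_-)\leq3+\tfrac k2 .
\end{equation}

Suppose that the pair is an unstarred row of Table \ref{table}. Let $W(y)$ be the length of the chord of $C_-$ at height $y$, measured by $L_1$. By \eqref{eq:chain}, we have $d\sigma=|dy|$ on all edges of $C_-\cap\p\D$ except $\{y=0\}$. The function $W$ is concave, and
\begin{equation}\label{eq:W}
W(1)=0,\qquad-\frac1t\leq W'\leq K-\frac1t,\qquad\rho_-=\frac{W(0)^2+2\int_0^1W\,dy}{\int_0^1W^2\,dy}.
\end{equation}
Also, $y(c_-)$ is the mean of $y$ for the weight $W^2$.

\begin{lemma}\label{lem:inner}
\leavevmode
\begin{enumerate}
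\item For a pair of type {\rm(b)}, $\rho_-\geq3+3t$.
\item For an unstarred row, $\rho_->3t+\frac3{K+1}$. For a starred row, $\rho_->3+\frac{3t}{K+1}$.
\item For an unstarred row with $t\geq\frac23$, $\rho_->B^0(c_-)$.
\item For an unstarred row, $\rho_->B(c_-)$ for every $(1,1)$-admissible $B(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The edge of $\Pi$ through $u_0$ and $u_1$ gives $(-1,-1)\in Q$. By \eqref{eq:flux}, applied to $-\ell$, the numerator of $\rho_-$ is at least $(1+t)\Vol(C_-)$. At the barycenter of $C_-$, both $y$ and $tL_1$ are at least $\frac13$. So the denominator is at most $\frac13\Vol(C_-)$.

(2) We use Favard's inequality $\int_0^1W^2\leq\frac43(\int_0^1W)^2$, valid for all nonnegative concave $W$. Put $S=2\int_0^1W$ and $W(0)=(1-\eta)/t$. By \eqref{eq:W},
\[
W(y)\leq\min\{(1-y)/t,\ W(0)+(K-1/t)y\},
\]
and the two lines meet over $[0,1]$. Thus $tS\leq1-\eta^2/(Kt)$, and
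\[
\rho_-\geq\frac{3W(0)^2}{S^2}+\frac3S\geq3(1-\eta)^2+3t+\frac{3\eta^2}K\geq3t+\frac3{K+1}.
\]
The second inequality is strict if $\eta\neq0$, and the third is strict if $\eta=0$. Before dilation the result reads $\rho_->3r_1+3r_0/(K+1)$. Exchanging the indices gives the starred case.

(3) Write $W=w(1-y)+G$ with $w=W(0)$. The measure $m=-W''$ on $(0,1)$ has mass at most $4$. Put $n=\int s\,dm(s)$ and $g=\int_0^1G$. We have $w+n=-W'(1)\leq\frac32$ and $2g=\int s(1-s)\,dm\leq n-n^2/4$. Hence
\[
1-2g\geq\Big(1-\frac n2\Big)^2\geq\Big(\frac14+\frac w2\Big)^2\geq\frac w2 .
\]
Next, put
\[
I=4\int_0^1(1-y)^2G\,dy=\int\frac{(1-s)-(1-s)^4}3\,dm(s).
\]
The last integrand is at most $s(1-s)$, and at most $4^{-4/3}<\frac16$. So $I\leq2g$ and $I<\frac23$. The barycenter bound and Favard's inequality give $2\int(1-y)G^2\leq\frac32\int G^2\leq2g^2$. Therefore
\begin{align*}
\frac{w^2}2+\int_0^1W\,dy-2\int_0^1(1-y)W^2\,dy
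&=w\Big(\frac12-I\Big)+g-2\int_0^1(1-y)G^2\,dy\\
&\geq w\Big(\frac12-I\Big)+g(1-2g)\geq w\Big(\frac12-\frac{3I}4\Big).
\end{align*}
If $w>0$, the last term is positive. If $w=0$, then $g(1-2g)>0$. By \eqref{eq:W}, this proves (3).

(4) This is Lemma \ref{lem:strip} with $c=1$.
\end{proof}

\subsection{The outer piece}

\begin{lemma}\label{lem:outer}
Let $\mu,\mu'$ satisfy \eqref{eq:mu}, and put $a_-=t\mu-1$ and $a_+=t\mu'+1$. Suppose that
\[
\nu\geq\max\Big\{0,\,-\frac{3a_-+5a_+}8,\,-\frac{a_-+3a_+}4\Big\},\qquad0<h\leq\max_{v\in Q}d\ell(v).
\]
Then $\rho_+\,y(c_+)\geq h/(h+\nu)$. Moreover,
\begin{equation}\label{eq:k}
\rho_+\geq B^k(c_+)\qquad\text{whenever}\qquad k\geq\frac{4\nu}{h(h+\nu)} .
\end{equation}
\end{lemma}

\begin{proof}
Write $(\mu,-1)=o-e$ and $(\mu',1)=o+e$. Then $dy(e)=1$ and $d\ell(o)=\frac12(a_-+a_+)$. Put $\gamma=d\ell(e)=\frac12(a_+-a_-)$. Every normal $u$ satisfies $1\geq-\langle u,o\rangle+|\langle u,e\rangle|$. Slice $C_+$ into chords parallel to $e$, and write $dx=d\xi\,dy$, where $\xi$ labels the chords. Since $\ell=0$ on $D$, the divergence theorem gives
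\begin{equation}\label{eq:chords}
\int_{C_+\cap\p\D}\ell\,d\sigma\geq d\ell(o)\Vol(C_+)+\int2\ell_\xi\,d\xi ,
\end{equation}
where $\ell_\xi$ is the value of $\ell$ at the midpoint of the chord.

Let $s=2y(c_+)$ and $E(y)=\frac4s(1-\frac ys)$. Consider a chord on which $y$ runs over $[y_0,y_0+w]$, and put $\omega=w/s$. We have $y_0\geq0$, and $2\ell_\xi\geq|\gamma|w$ because $\ell\geq0$ on the chord. Since $E(y)\leq E(y-y_0)$,
\begin{align*}
2\ell_\xi-\int_{y_0}^{y_0+w}E\ell\,dy
&\geq2\ell_\xi(1-\omega)^2+\frac{\gamma w\omega^2}3\\
&\geq w\Big(|\gamma|(1-\omega)^2+\frac{\gamma\omega^2}3\Big)\geq w\min\Big\{\frac\gamma4,\frac\gamma2\Big\}.
\end{align*}
By assumption $d\ell(o)+\min\{\gamma/4,\gamma/2\}\geq-\nu$. Let $\bar\ell$ be the average of $\ell$ over $C_+$. Since $E(c_+)=1/y(c_+)$, inequalities \eqref{eq:chords} and \eqref{eq:flux} give respectively
\[
\rho_+\geq\frac1{y(c_+)}-\frac\nu{\bar\ell},\qquad\rho_+\geq\frac h{\bar\ell}.
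\]
Eliminating $\bar\ell$ proves the first assertion. By the Cauchy--Schwarz inequality $\bar\ell\leq\ell(c_+)$, so $\rho_+\ell(c_+)\geq h$. Thus $Y=y(c_+)+\frac k4\ell(c_+)$ satisfies
\[
\rho_+Y\geq\frac h{h+\nu}+\frac{kh}4\geq1 .
\]
Finally, $1/Y\geq4(1-Y)=B^k(c_+)$.
\end{proof}

\section{Relative $K$-stability of toric weak del Pezzo surfaces}\label{sec:proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
In each case we find a function $B$ which contradicts Lemma \ref{lem:compare}.

\smallskip
\emph{Case 1: type} (a). After a dilation, $r_0=r_1=1$. Let $W(y)$ be the lattice length of the horizontal chord of one of the two pieces. Scale $\ell$ so that $|\ell|$ is the horizontal lattice distance from $D$. For the constant $c$ of Lemma \ref{lem:pairs}(a), we have $W'(0)-W'(1)\leq4c$, and $d\sigma\geq c|dy|$ on the non-horizontal edges. So the ratio $\rho$ of this piece satisfies
\[
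\rho\int_0^1W^2\,dy\geq W(0)^2+W(1)^2+2c\int_0^1W\,dy .
\]
By Lemmas \ref{lem:second} and \ref{lem:strip}, the function $B=A_D(y)$ satisfies $B(c_\pm)<\rho_\pm$. Also $B(z)=A(z)$.

\smallskip
In the other cases, exchange the indices if necessary so that $r_0(1-y(z))\geq r_1y(z)$. Then normalize as in Section \ref{sec:pieces}. By \eqref{eq:upper} and \eqref{eq:bary},
\begin{equation}\label{eq:z}
\frac14\leq y(z)\leq\frac1{1+t},\qquad t\leq3,\qquad A(z)\leq B^k(z)\quad\text{for all }k .
\end{equation}

\emph{Case 2: type} (b). We may take $\mu=-1$. As noted before \eqref{eq:flux}, $Q$ contains a vector $(\mu',1)$, and necessarily $\mu'\geq-1$. It also contains $(\frac13,\frac13)$, because $-Q\subset3Q$. Hence
\[
\max_Qd\ell\geq\max\{1-t,(1+t)/3\}\geq\tfrac12 .
\]
Lemma \ref{lem:outer} therefore applies with $h=\frac12$, $\nu=(t-\frac14)_+$ and $k=8(4t-1)_+/(4t+1)$. We have $k<6t$, because $12t^2-13t+4$ has no real root. By \eqref{eq:Bk} and Lemma \ref{lem:inner}(1), we can take $B=B^k$.

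\smallskip
\emph{Case 3: row $5^*$.} Here $a_-=-1$, $a_+=1-t$ and $(1,0)\in Q$. Take $h=t$. We claim that $k=2t$ satisfies the condition in \eqref{eq:k}. For $t\geq2$ this follows from $4/t\leq2t$. For $t\leq2$ take $\nu=(5t-2)_+/8$. If $\nu>0$, the condition is $13t^3-2t^2-10t+4\geq0$. This holds because
\[
13t^3-2t^2-10t+4=\tfrac1{13}t(13t-7)^2+\big(12t^2-\tfrac{179}{13}t+4\big)
\]
and $(179/13)^2<192$. Lemma \ref{lem:inner}(2) with $K=2$ gives $\rho_->3+t$. So we can take $B=B^{2t}$.

\smallskip
In all remaining rows $\mu+\mu'\geq0$, that is, $a_-+a_+\geq0$. So we may take $\nu=\frac12(-a_+)_+$. Since $t\leq3$, the table shows that $\nu=0$ unless $\mu'=-1$ and $t>1$.

\smallskip
\emph{Case 4: the remaining rows, with $t\geq1$.} If $\nu>0$, then $\nu=(t-1)/2$ and the row is $4$, $7^*$, $8$ or $10$. In row $4$ we have $(1,0)\in Q$, and in the other three $a_-\geq2t-1\geq t$. So we may take $h=t$, and then $4\nu/h^2\leq\frac12$. Thus $k=\frac12$ always satisfies the condition in \eqref{eq:k}. Lemma \ref{lem:inner}(2) gives $\rho_->3+\frac35$, so we can take $B=B^{1/2}$.

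\smallskip
\emph{Case 5: the remaining rows, with $t<1$.} Now $\nu=0$, so
\begin{equation}\label{eq:hyp}
\rho_+\geq1/y(c_+)\geq B^0(c_+).
\end{equation}
If the row is starred, or if $t\geq\frac23$, then $B=B^0$ works by Lemma \ref{lem:inner}(2) or (3).

It remains to treat unstarred rows with $t<\frac23$. By Lemma \ref{lem:inner}(4), \eqref{eq:bary} and \eqref{eq:hyp}, it is enough to find a $(1,1)$-admissible $B(y)$ such that $B(z)\geq A(z)$, and $B(y)\leq1/y$ for $y\geq\frac14$.

Suppose that $A_D(1)\leq0$. Take $B=A_D$, which is $(1,1)$-admissible because $t<1$. Since $B(\frac14)\leq3$, we have $B\leq4(1-y)\leq1/y$ on $[\frac14,1]$. Since $A(z)>0$, the function $B$ is decreasing, so $B\leq0$ for $y\geq1$.

Suppose that $A_D(1)>0$. Take $B=(22-18y)/7$. Then $yB(y)\leq\frac{121}{126}<1$. For $\phi=a+b\zeta$,
\[
\phi(0)^2+\phi(1)^2-\int_0^1B\phi^2\,dy=\tfrac17(a+3b)^2+\tfrac2{21}b^2,
\]
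so $B$ is $(1,1)$-admissible. By Lemma \ref{lem:second},
\[
A_D(\tfrac14)=\tfrac32A_D(\tfrac12)-\tfrac12A_D(1)<\tfrac32(1+t)<\tfrac52=B(\tfrac14).
\]
At $y_*=\min\{\frac1{1+t},\frac34\}\geq\frac35$, inequality \eqref{eq:upper} gives $A_D(y_*)\leq4(1-y_*)\leq B(y_*)$. By \eqref{eq:bary} and \eqref{eq:z}, $y(z)$ lies in $[\frac14,y_*]$. Hence $A(z)\leq B(z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polygon}]
We may assume that $\D$ is a $\Pi$-polygon. The points $(\pm1,0)$ and $(0,\pm1)$ lie on $\p\Pi$, so the Minkowski sums
\[
\D_s=(1-s)[0,1]^2+s\D,\qquad0\leq s\leq1,
\]
are $\Pi$-polygons. Their boundary measures and their affine functions $A_s$ depend continuously on $s$.

Let $\mathcal S$ be the set of $s$ for which $\cL_{\D_s}(\ell_+)\geq0$ for all affine $\ell$. This set is closed. It contains $0$, since $A_0=4$ and the average of a convex function over a horizontal or vertical chord of the square is at most its average at the two ends.

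We show that $\mathcal S$ is open. The origin is interior to $Q$. By \eqref{eq:flux}, there is $h_0>0$ such that, whenever $|d\ell|=1$,
\[
\cL_{\D_s}(\ell_+)\geq\Big(h_0-\max_{\D_s}|A_s|\cdot\max_{\D_s}\ell\Big)\Vol(\D_s\cap\{\ell>0\}).
\]
The same bound holds with $-\ell$ in place of $\ell$ on the right. So there is $\eta>0$, independent of $s$, such that $\cL_{\D_s}$ is positive on a crease function $\ell_+$ with $|d\ell|=1$ unless $\max_{\D_s}\ell\geq\eta$ and $\min_{\D_s}\ell\leq-\eta$. The pairs $(s,\ell)$ satisfying these last conditions form a compact set, on which $\cL_{\D_s}(\ell_+)$ is continuous. If $s_0\in\mathcal S$, this function is positive for $s=s_0$ by Proposition \ref{prop:key}, and hence for $s$ near $s_0$.

Thus $\mathcal S=[0,1]$. Propositions \ref{prop:key} and \ref{prop:crease}, applied to $\D_1=\D$, complete the proof.
\end{proof}

Theorem \ref{thm:main} follows from Theorems \ref{thm:polygon} and \ref{thm:YTD}.

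\section{An example}\label{sec:example}

The polygon $\Pi_3$ attains the constant $4$ in Lemma \ref{lem:strip}. The following example shows what happens when the slopes vary by $5$. Like the example of Wang and Zhou \cite{WZ}, it has nine edges.

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $X$ be the smooth toric surface with normals
\[
(0,-1),\ (1,0),\ (1,1),\ (1,2),\ (1,3),\ (1,4),\ (1,5),\ (0,1),\ (-1,-2).
\]
The corresponding self-intersections are $-2,-1,-2,-2,-2,-2,-1,-3,0$. For large $R$ consider
\[
\D_R=\{0\leq x_2\leq1,\ \ x_1\geq0,\ \ x_1+5x_2\geq\tfrac52,\ \ x_1+2x_2\leq R\}.
\]
On the rectangle $\frac52\leq x_1\leq R-2$, the signed measure $d\sigma-2\,dx$ annihilates every function which is affine in $x_2$. Its mass to the left of the rectangle is $\frac72-\frac{15}4=-\frac14$, and its mass to the right is $3-2=1$.

Put $s=x_1/R$. The equations defining $A$ show that $R(A-2)$ converges, as $R\to\infty$, to an affine function of $(s,x_2)$ on the unit square. The average $a(s)$ of this limit over $x_2$ satisfies $\int_0^1a\,ds=\frac34$ and $\int_0^1sa\,ds=1$. So $a(s)=\frac{15}2s-3$. For $0<b<1$ we obtain
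\[
\lim_{R\to\infty}\cL_{\D_R}\big((b-s)_+\big)=-\frac b4-\int_0^b(b-s)\,a(s)\,ds=-\frac b4(1-b)(1-5b).
\]
This is negative for $b=\frac1{10}$.

Fix a large integer $R$. Replace the vertex $(0,\frac12)$ by four short edges with normals $(1,1),\dots,(1,4)$ and rational vertices. By continuity the functional remains negative on $(b-s)_+$. A dilation of the new polygon is the moment polygon of a polarization of $X$. This polarization is relatively $K$-unstable, so it contains no extremal metric \cite{SS}.
\end{proof}

Our argument does not decide whether every Delzant polygon with at most eight edges is stable. It does show that an unstable one must correspond to a surface with a curve of self-intersection at most $-3$.

\end{document}
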